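\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title[Parabolic Monge-Amp\`ere equation with analytic singularities]{Sharp asymptotics for the parabolic complex Monge-Amp\`ere equation with analytic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak solution of $\dot u=\log\det(u_{\alpha\bar\beta})+f$ in a strictly pseudoconvex domain when the initial datum has arbitrary analytic singularities. The error is bounded uniformly in space and time. The solution follows a minimal model program: it has logarithmic poles, and cusps whose exponents are read off from the log canonical centres of the current model. The formula remains valid through every divisorial contraction and flip, and it detects Type II singularities of the K\"ahler-Ricci flow there.
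\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $n\ge2$, let $\Omega\subset\C^n$ be a bounded strictly pseudoconvex domain with smooth boundary, and let $T>0$. This paper concerns the problem
\begin{equation}\label{PMA}
\begin{cases}
\dot u=\log\det(u_{\alpha\bar\beta})+f(z,t)&\text{in }\Omega\times(0,T),\\
u=\varphi&\text{on }\partial\Omega\times[0,T),\\
u=u_0&\text{on }\bar\Omega\times\{0\}.
\end{cases}
\end{equation}
The data $\varphi,f$ are smooth on $\bar\Omega\times[0,T]$. The function $u_0$ is plurisubharmonic (psh) near $\bar\Omega$ and equals $\varphi(\cdot,0)$ on $\partial\Omega$. For $f=0$ this is the K\"ahler-Ricci flow of $dd^cu$. An extra term $-\gamma u$ with $\gamma>0$ is removed by taking $e^{\gamma t}u$ as the unknown and $(e^{\gamma t}-1)/\gamma$ as the time.

Do \cite{Do} proved that \eqref{PMA} has a unique \emph{weak solution}, that is, a decreasing limit of smooth solutions, and began to describe its singularities. If $u_0$ lies between two multiples of $\log|z-a|$ near each pole $a$, he showed that $u$ is smooth off the poles for $t>0$. When the two multiples agree, he computed the Lelong number of $u(\cdot,t)$. The theory on compact K\"ahler manifolds is due to Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL}. In that setting Di Nezza, Guedj and Lu recently found the solution up to a bounded error for normal crossing divisors with ample components \cite{DGL1}, and for the pole $\log|z|^2$ before it disappears \cite[Theorem D]{DGL2}. They also have a nearly sharp estimate for a family of toric poles, and a description for small times when a certain class on a log resolution is K\"ahler \cite{DGL2}.

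We treat all analytic singularities and all times. The boundary condition forces such singularities to be isolated. So we assume that $u_0$ is locally bounded off a finite set, and that near each pole, which we move to the origin,
$$u_0=c_0\log\sum_k|g_k|^2+O(1),\qquad c_0>0,$$
with $g_k$ holomorphic. We may take the $g_k$ to be polynomials whose only common zero is $0$. Fix a small ball $\B$ centred at $0$, and write $u_t=u(\cdot,t)$. The answer has two ingredients.

\emph{The poles.} Let $Y'\to\C^n$ be a log resolution of the ideal $(g_k)$ that is an isomorphism over $\C^n\setminus\{0\}$. Let $E'$ be its reduced exceptional divisor, let $A'=K_{Y'/\C^n}+E'$, and let $D'$ be $c_0$ times the divisor of the ideal. For $t>0$ the divisor $tA'-D'$ has an ample model over $\C^n$, which changes only at finitely many \emph{critical times} $t_1<\dots<t_N$ (Lemma \ref{models}). Put $t_0=0$ and $t_{N+1}=\infty$. Denote the model by $Y_i$ for $t_i<t<t_{i+1}$ and by $\bar Y_i$ for $t=t_i$. There are birational morphisms
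$$Y_{i-1}\longrightarrow\bar Y_i\longleftarrow Y_i .$$
The last critical time is the Arnold multiplicity of $u_0$ at $0$, and $\bar Y_N=Y_N=\C^n$. Let $E_i,A_i,D_i$ be the images of $E',A',D'$ on $Y_i$. Using canonical sections and smooth Hermitian metrics, set
$$\Lambda^i_t=\log|\sigma_{D_i}|^2-t\log|\sigma_{A_i}|^2 .$$
We regard functions on the models as functions on $\B\setminus\{0\}$.

\emph{The cusps.} The pairs $(Y_i,E_i)$ are log canonical (lc). Let $W$ be an lc centre of an lc pair of dimension $n$. On a log resolution, consider the strata of the coefficient one part of the boundary that map onto $W$, and let $\nu(W)$ be the largest codimension of such a stratum. Put
$$Z_j=\bigcup_{\operatorname{codim}W\ge j}W,\qquad Z_j'=\bigcup_{\nu(W)\ge j}W,\qquad \cZ=(Z_1,\dots,Z_n,Z_1',\dots,Z_n').$$
Sums over $Z\in\cZ$ always have $2n$ terms. For a closed algebraic set $Z$ put $\ell_Z=1-\log d(\cdot,Z)$, where distances are normalised to be at most $1$ and $\ell_\emptyset=1$.

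Given $t$, let $t_i$ with $i\ge1$ be a nearest critical time, and let $\tau=|t-t_i|$. If $t\le t_i$ we use the family $\cZ$ of $Y_{i-1}$ and put $\Lambda_t=\Lambda_t^{i-1}$. If $t>t_i$ we use that of $Y_i$ and put $\Lambda_t=\Lambda^i_t$. In both cases $\bar Z\subset\bar Y_i$ is the image of the corresponding member of the family of $Y_{i-1}$.

We can now state the results.

\begin{The}\label{main}
For every $T'<T$, the weak solution of \eqref{PMA} satisfies
$$u_t=\Lambda_t-t\sum_{Z\in\cZ}\log\Big(\ell_Z+\min\Big\{\frac1\tau,\ \ell_{\bar Z}\Big\}\Big)+O(1),$$
uniformly on $(\B\setminus\{0\})\times[0,T']$, critical times included.
\end{The}

Away from the critical times this reads $u_t=\Lambda_t-t\sum\log\ell_Z+O(1)$. At the last critical time every nonempty $\bar Z$ is the origin, which gives the following.

\begin{Cor}\label{last}
Let $k=\max\operatorname{codim}W+\max\nu(W)$, the maxima being over the lc centres of $(Y_{N-1},E_{N-1})$. Then $2\le k\le2n$, and uniformly for $t_N\le t\le T'$,
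$$u_t(z)=-kt\log\min\Big\{-\log|z|,\ \frac1{t-t_N}\Big\}+O(1).$$
\end{Cor}

\begin{The}\label{curv}
Let $0<\epsilon<T'<T$.
\begin{itemize}
\item[(a)] Uniformly for $z\in\B\setminus\{0\}$ and noncritical $t\in[\epsilon,T']$,
$$\log\det(u_{\alpha\bar\beta})=-\log|\sigma_A|^2-\sum_{Z\in\cZ}\log\ell_Z+O(1/\tau),$$
where $A$ and $\cZ$ belong to the model at time $t$.
\item[(b)] Let $f=0$ and let $R$ be the scalar curvature of $dd^cu$. Fix a critical time $t_i<T$ and one side of it. Let $I(\tau,K)$ be the set of times on that side whose distance to $t_i$ lies in $[\tau,K\tau]$. For every $K>1$ and all small $\tau$,
$$\sup_{z\in\B\setminus\{0\}}\int_{I(\tau,K)}|R|\,dt\le\frac{C_K}\tau .$$
Suppose that, in the model of that side, some $Z\in\cZ$ is strictly smaller than the preimage of $\bar Z$. Then there are $K,c>0$ such that this supremum is at least $c/\tau$ for all small $\tau$. In particular $\limsup|t-t_i|^2\sup_zR>0$ as $t\to t_i$ from that side. This always happens to the right of $t_N$.
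\end{itemize}
\end{The}

For $u_0=\log|z|^2$, the model $Y_0$ is the blow-up of the origin and $t_1=1/n$. We get $u_t=(1-nt)\log|z|^2-2t\log(-\log|z|)+O(1)$ up to and including time $1/n$, and then Corollary \ref{last} with $k=2$. For an example with two critical times, take $n=2$, integers $a>b>0$, and $u_0=a\log|z|^2+b\log(|z_1|^2+|z_2|^4)$ near $0$. Then $t_1=b$ and $t_2=(a+b)/2$, and for $t_1\le t\le t_2$,
\begin{multline*}
u_t=(a+b-2t)\log|z|^2-2t\log(-\log|z|)\\
-2t\log\min\Big\{\frac1{t-b},\ 2-\log\Big(|z|+\frac{|z_1|}{|z|}\Big)\Big\}+O(1).
\end{multline*}

The link between the flow and the minimal model program goes back to Song and Tian \cite{ST}. In complex dimension one, the curvature rate $\tau^{-2}$ was found by Daskalopoulos and Hamilton \cite{DH} for a collapsing surface with a cusp, and by Topping and Yin \cite{TY} for a contracting cusp. Lott and Zhang \cite{LZ} gave a sufficient condition for Type II singularities on quasi-projective manifolds. Our upper bound for $R$ is an average in time; we do not prove a pointwise one. For K\"ahler-Einstein potentials on lc varieties, the exponent $n+\nu$ appears, with a small loss, in the lower bounds of Di Nezza-Guedj-Guenancia \cite{DGG} and Tang \cite{Ta}; see also \cite{DFS}.

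The main tool is a Harnack inequality for psh functions on a normal variety, at several logarithmic scales at once (Section \ref{secH}). It is a quantitative relative of Izumi's theorem and of its psh version in \cite[Appendix A]{BBEGZ}. To cross a critical time we apply it on the cone over $Y_{i-1}\to\bar Y_i$, at height $e^{-1/\tau}$; this explains the shape of the formula. The subsolutions come from a uniform Skoda inequality, in the spirit of Y.~Li \cite{Li}.

\section{Preliminaries}
\subsection{Distances}
Varieties are irreducible and quasi-projective, with the chordal distance of a projective embedding. All estimates take place on fixed compact subsets. The symbols $\lesssim$ and $\asymp$ hide constants. ``Small $r$'' means $r\le r_0$, and $r_0$ never depends on the exponents called $\kappa$.

A semialgebraic function on $(0,r_0]$, $r_0<1$, which is locally bounded below by positive constants is at least $r^\kappa$ for some $\kappa$. We use the following forms of this \L ojasiewicz inequality \cite{BCR}.
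\begin{itemize}
\item[(L1)] $\ell_{g^{-1}(Z)}\asymp\ell_Z\circ g$ for a morphism $g$. Also $\ell_{Z\cup W}\asymp\ell_Z+\ell_W$ and $\ell_{Z\cap W}\asymp\min\{\ell_Z,\ell_W\}$.
\item[(L2)] Given a proper algebraic subset, every ball of small radius $r$ contains a ball of radius $r^\kappa$ at distance at least $r^\kappa$ from it.
\item[(L3)] Under a dominant morphism, the image of every ball of small radius $r$ contains a ball of radius $r^\kappa$.
\end{itemize}
If $Z$ is cut out by homogeneous polynomials $\sigma_k$ of equal degree, we put $\rho_Z=\log\sum|\sigma_k|^2-C\le-1$, with Fubini-Study norms, and $\rho_\emptyset=-1$. This function is quasi-psh and $-\rho_Z\asymp\ell_Z$. On a normal variety, a psh function that is defined off an analytic set and bounded above extends to a psh function.

\subsection{Log canonical centres}\label{seclc}
Let $(X,\Delta)$ be an lc pair with $\Delta\ge0$. The number $\nu(W)$ does not depend on the log resolution, and depends only on the pair near the generic point of $W$; see \cite{dFKX}. Let $\pi:(\tilde X,\tilde\Delta)\to(X,\Delta)$ be a crepant dlt modification \cite[Theorem 1.34]{Ko}. We call $\tilde X$ and the lc centres of $(\tilde X,\tilde\Delta)$ \emph{strata}. They are normal, and they compute $\nu$. At the generic point of a stratum of codimension $p$, the variety $\tilde X$ is smooth and $\tilde\Delta$ is a reduced normal crossing divisor with $p$ components.

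Let $f_S:S\to V_S$ be the Stein factorisation of $\pi|_S$. Then $V_S$ is normal and $V_{\tilde X}=X$. An inclusion $S'\subset S$ induces a finite morphism $\iota:V_{S'}\to V_S$.

\begin{The}[Koll\'ar {\cite[Theorem 4.40, Corollary 4.42]{Ko}}]\label{kollar}
\
\begin{itemize}
\item[(a)] The preimage in $V_S$ of an lc centre of $(X,\Delta)$ is a union of images of strata contained in $S$.
\item[(b)] Among the strata whose image contains a given scheme point of $X$, the minimal ones all have the same dimension.
\end{itemize}
\end{The}
Part (b), applied to the generic point of $\pi(S)$, has this consequence:
\begin{equation}\label{link}
\begin{gathered}
\text{if $\pi(S)\subset Z_j'$ and $\operatorname{codim}S<j$, then some stratum}\\
\text{of codimension one in $S$ maps onto $V_S$.}
\end{gathered}
\end{equation}

\subsection{The models}
Let $\Gamma_i\subset\bar Y_i$ be the smallest closed set off which $Y_{i-1}\to\bar Y_i\leftarrow Y_i$ are both isomorphisms, and let $\Sigma_i$ be its preimage in $Y_i$.

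\begin{Lem}\label{models}
The models exist and are finite in number, as stated in the introduction. The divisors $A_i$ and $D_i/c_0$ are $\Q$-Cartier, the pairs $(Y_i,E_i)$ are lc, and $\Lambda_0^0=u_0+O(1)$. For $1\le i\le N$:
\begin{itemize}
\item[(a)] $-A_{i-1}$ and $A_i$ are ample over $\bar Y_i$, and $\Sigma_i$ contains no lc centre of $(Y_i,E_i)$;
\item[(b)] $|\Lambda_t^{i-1}-\Lambda^i_t|\le C(1+|t-t_i|\,\ell_{\Sigma_i})$ for $0\le t\le\max\{T,t_N\}$;
\item[(c)] $\ell_Z\lesssim\ell_{\bar Z}$ on both sides, and $\ell_{\bar Z}\lesssim\ell_Z+\ell_{\Sigma_i}$ for the members $Z$ of the family of $Y_i$.
\end{itemize}
\end{Lem}
\begin{proof}
We have $A'\sim K_{Y'}+E'$, the divisor $-D'$ is semiample, and $(Y',E'-\epsilon D')$ is klt for small $\epsilon>0$. Hence for $t$ in a compact subinterval of $(0,\infty)$, the divisor $A'-D'/t$ is $\R$-linearly equivalent to a klt adjoint divisor depending affinely on $1/t$. By \cite[Theorem 1.2, Corollary 1.1.5]{BCHM} the ample models exist, and there are finitely many on this subinterval. At an end of the interval of $Y_i$, the divisor $tA_i-D_i$ is the pull-back of an ample divisor from the model at that time.

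The divisor $D'$ is trivial over the normalised blow-up $\bar Y_0$ of the ideal. So \cite{BCHM} also gives the lc model $(Y_0,E_0)$ of $(Y',E')$ over $\bar Y_0$. On it $tA_0-D_0$ is ample for small $t$, so $Y_0$ is the ample model for all small $t$, and $\Lambda^0_0=u_0+O(1)$. The model is $\C^n$ exactly when $tA'-D'\ge0$, which identifies $t_N$. Since $tA_i-D_i$ is ample for $t$ in an open interval, $A_i$ and $D_i/c_0$ are $\Q$-Cartier, and the ampleness in (a) follows.

On a common resolution of $Y_{i-1}$ and $Y_i$, let $F$ be the pull-back of $A_{i-1}$ minus that of $A_i$. It is exceptional and anti-nef over $\bar Y_i$, and negative on some curve over each point of $\Gamma_i$. By the negativity lemma, $F\ge0$ and its support is the preimage of $\Gamma_i$. Log discrepancies increase by the coefficients of $F$ when we pass from $Y_{i-1}$ to $Y_i$. So by induction $(Y_i,E_i)$ is lc, and it has no lc centre in $\Sigma_i$. Next, $\Lambda_t^{i-1}-\Lambda_t^i=-(t-t_i)\log|\sigma_F|^2+O(1)$, which gives (b). Finally, the two families $\cZ$ agree off $\Gamma_i$. So in $Y_i$ the preimage of $\bar Z$ lies between $Z$ and $Z\cup\Sigma_i$, and (c) follows from (L1).
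\end{proof}

For $i<N$ the support of $E_i$ is the fibre over $0$. The volume form adapted to $(Y_i,E_i)$ is $\mu_i=|\sigma_{A_i}|^{-2}dV$, where $dV$ is Lebesgue measure on $\C^n$. We put
$$\Psi^i=-\sum_{Z\in\cZ}\log\ell_Z\qquad\text{on }Y_i.$$

\subsection{The uniform Ko\l odziej estimate}
\begin{The}[{\cite[Theorem A]{DGG}}]\label{DGG}
Let $\theta$ be a K\"ahler form on a compact $n$-dimensional manifold, and $\mathbf P$ a probability measure with an $L^q$ density for some $q>1$. Suppose that $\int e^{-\alpha h}d\mathbf P\le C$ for all $\theta$-psh $h$ with $\sup h=0$. Then the solution of $(\theta+dd^ch)^n=(\int\theta^n)\mathbf P$ with $\sup h=0$ is bounded by a constant depending only on $n,\alpha,C$.
\end{The}

\section{Some properties of weak solutions}
Fix $T'<T$; all times below lie in $[0,T']$. By \cite[Theorem 1.4]{Do}, $u$ is a smooth solution on $(\B\setminus\{0\})\times(0,T)$. Let $u_m\searrow u$ be the smooth solutions constructed in \cite[Lemma 3.1, Proposition 3.2]{Do}. Their boundary values $\varphi_m$ are explicit. They satisfy $|\varphi_m|+t|\dot\varphi_m|\le C$, and $\varphi_m-\varphi$ is constant after a time that tends to $0$.

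Parts (b) and (d) of the next lemma are the analogues in a domain of estimates from \cite{GZ,DGL1}; compare \cite[Lemma 4.1]{Do}.

\begin{Lem}\label{basic}
For $0\le s<t$:
\begin{itemize}
\item[(a)] $u_0-C\le u\le u_m\le C$;
\item[(b)] $(t-s)\dot u_m(t)\le u_m(t)-u_m(s)+C$;
\item[(c)] $u_s\ge\frac stu_t+(1-\frac st)u_0-C$;
\item[(d)] $\ddot u\le C_\epsilon$ for times at least $\epsilon$;
\item[(e)] $\bar u_t=\frac1t\int_0^tu_s\,ds$ satisfies $(dd^c\bar u_t)^n\ge c\,e^{(u_t-u_0)/t}dV$ on $\B\setminus\{0\}$, and the right side has finite mass near $0$.
\end{itemize}
\end{Lem}
\begin{proof}
Part (a) is \cite[Lemma 3.7]{Do}. Let $\Box=\partial_t-\sum u_m^{\alpha\bar\beta}\partial_\alpha\partial_{\bar\beta}$. Then
$$\Box\big((t-s)\dot u_m-u_m+u_m(s)\big)\le(t-s)\dot f+n,$$
and the function in brackets is bounded on the parabolic boundary. This gives (b). For $s=0$, (b) says that $(u_m(t)-u_m(0)+C)/t$ decreases, which gives (c). For (d), apply the maximum principle to $(t-\epsilon/2)\ddot u_m$ with $m$ large, using $\Box\ddot u_m\le-\frac1n(\ddot u_m-\dot f)^2+\ddot f$.

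The inequality in (e) holds for $u_m$ by concavity of $\log\det$, and passes to the limit off the pole. The $u_m$ are uniformly bounded near $\partial\B$, so the Monge-Amp\`ere masses of their time averages near $0$ are uniformly bounded. Fatou's lemma gives the last assertion.
\end{proof}

\begin{Lem}\label{qpsh}
The function $\phi^i_s=u_s-\Lambda_s^i$ extends to the part of $Y_i$ over $\B$. There it satisfies $dd^c\phi^i_s\ge-C\omega$ and $\phi_s^i\le C$, uniformly in $s$, where $\omega$ is a K\"ahler form.
\end{Lem}
\begin{proof}
Let $\{z_1=0\}$ be a component of $E_i$ near a general point, with coefficients $d$ in $D_i$ and $b$ in $A_i$. Then $dV\asymp|z_1|^{2b-2}dV(z)$ and $u_0\le d\log|z_1|^2+C$. For $s>0$ write $u_s=\lambda\log|z_1|^2+u'$, with $u'$ psh of generic Lelong number zero. The mean of $u'$ over $\{|z_1|=r\}$ is $o(\log r)$. So Lemma \ref{basic}(e) and Jensen's inequality give $(\lambda-d)/s+b\ge0$, that is, $\lambda\ge d-sb$.

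Thus $\phi^i_s$ is $C\omega$-psh off a set of codimension two, hence everywhere by normality. It is uniformly bounded above away from $E_i$. Near a point of $E_i$, take a finite map onto a polydisc that sends $E_i$ into $\{w_1=0\}$. The maximum principle bounds $\phi_s^i$ by its values over a distinguished boundary, which avoids $E_i$.
\end{proof}

\begin{Lem}\label{comp}
Let $s<s'$. Below, $w\le C_1$ is psh in $z$, and $g$ is continuous, for $z\ne0$ near $\bar\B$. The constant $C$ depends only on $C_1$ and the data.
\begin{itemize}
\item[(a)] If $(dd^cw)^n\ge e^gdV$ and $w\le u_s+(s'-s)g+C_1$, then $w\le u_{s'}+C$.
\item[(b)] Let $w,g$ depend on $t\in[s,s')$, with $w$ jointly upper semicontinuous and $g$ jointly continuous. If $(dd^cw_t)^n\ge e^{g_t}dV$, if $w_s\le u_s+C_1$, and if the upper left time derivative of $w$ is at most $g+C_1$, then $w\le u+C$.
\end{itemize}
\end{Lem}
\begin{proof}
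Suppose that $w+\epsilon\log|z|-u_m$ has an interior maximum in $z$. Since $w$ is a viscosity subsolution \cite[Proposition 1.3]{EGZ}, we get $\dot u_m\ge g-C$ at that point. In case (a), Lemma \ref{basic}(b) then gives $u_m(s')\ge u_s+(s'-s)g-C\ge w-C$ there. In case (b), it follows that $w+\epsilon\log|z|-u_m-C_2t$ attains its maximum on the parabolic boundary, if $C_2$ is large. On $\partial\B$ the functions $u_m$ are uniformly bounded. Let $\epsilon\to0$ and $m\to\infty$.
\end{proof}

\begin{Rem}
The rest of the paper uses only the conclusions of this section. They also hold, in a coordinate ball, for the maximal flow on a compact K\"ahler manifold starting from a potential with isolated analytic singularities; see \cite[\S1]{DGL1} and \cite{DL}. So Theorem \ref{main} holds in that setting too.
\end{Rem}

\section{A Harnack inequality}\label{secH}
\subsection{One scale}
\begin{Lem}\label{H1}
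Let $V$ be a normal variety. There is $a\in(0,1)$ such that for every $\kappa\ge1$ there is $C$ with the following property. If $r$ is small, $d(x,y)\le r$, and $v\le0$ is psh on $B(x,r^a)$, then
$$\sup_{B(y,r^\kappa)}v\ge Cv(x).$$
\end{Lem}
\begin{proof}
We may assume that $V$ is affine, that $v(x)>-\infty$, and, after subtracting a small constant, that $\sup v<0$. Let $F:V\to\C^m$ be finite and surjective of degree $d$, and a covering off a hypersurface $H$. Put $\delta(x)=d(F(x),H)$. Let $G(x,s)$ be the component of $F^{-1}(B(F(x),s))$ containing $x$. It maps properly onto the ball. By H\"older continuity of the roots of monic polynomials, $\operatorname{diam}G(x,s)\le s^\beta$ for a fixed $\beta\in(0,1)$ and small $s$.

\emph{Step 1: paths.} There is $b>0$ such that for every $\kappa$ there is $\kappa'$ with this property: if $d(x,y)\le r$ and $\delta(x),\delta(y)\ge r^\kappa$, then $x$ and $y$ are joined by a path in $B(x,r^b)\cap\{\delta>r^{\kappa'}\}$.

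Indeed, by Hardt's triviality theorem \cite{BCR}, lying in one component of $B(x,s)\cap\{\delta>\eta\}$ is a semialgebraic condition on $(x,y,s,\eta)$. As $V$ is locally connected, the \L ojasiewicz inequality gives $b$ such that any two points at distance at most $r$ lie in one component of $B(x,r^b)$. As $V$ is normal, this component stays connected when $F^{-1}(H)$ is removed. Take $b,\kappa$ rational. The best $\eta$ valid for all pairs is then a semialgebraic function of $r$. By compactness it is locally bounded below, which gives $\kappa'$.

\emph{Step 2: three circles.} Let $\sigma\le0$ be psh on $B(\xi_0,s)\subset\C^m$, with $s$ small, and let $\xi,\zeta\in B(\xi_0,s^2)$. Convexity of $\theta\mapsto\sup_{B(\xi,e^\theta)}\sigma$ gives
\begin{equation}\label{3c}
\sup_{B(\xi,s^\kappa)}\sigma\ge2\kappa\,\sigma(\zeta)\qquad(\kappa\ge2).
\end{equation}
On a set $G(x,s)$, let $\sigma_k(\xi)$ be the sum of the $k$ largest values of $v$ over $\xi\notin H$. It extends to a negative psh function on $B(F(x),s)$, and $\sigma_1(F(x))\ge v(x)$.

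\emph{Step 3: endpoints.} Apply (L2) and \eqref{3c} to $\sigma_1$ on $G(x,r^{1/2})$. This gives $x'\in G(x,r^{1/2})$ with $\delta(x')\ge r^{\kappa_1}$ and $v(x')\ge Cv(x)$. Enlarging $\kappa_1$, choose $y'\in B(y,r^\kappa/2)$ with $\delta(y')\ge r^{\kappa_1}$. Join $x'$ to $y'$ by a path $\gamma$ as in Step 1. Take $\rho=r^{\kappa_2}$ so small that $\delta>10\rho$ on $\gamma$ and $G(y',\rho)\subset B(y,r^\kappa)$. There is $b'>0$, independent of $\kappa$, such that for $s=r^{b'}$ the path lies in $G(x,s)$ and the $\rho$-neighbourhood of $F(\gamma)$ lies in $B(F(x),s^2)$. We take $a=\beta b'/2$.

\emph{Step 4: sheets.} Form the $\sigma_k$ on $G(x,s)$, and put $\eta_k=-\sup_{B(F(x),s^2)}\sigma_k$. Let $\xi\in F(\gamma)$. Over $B(\xi,10\rho)$ the function $v$ has at most $d$ branches $v_k$. Order them so that $\epsilon_k=-\sup_{B(\xi,\rho)}v_k$ increases with $k$. By the sub-mean value inequality, the mean of $v_k$ over $B(\xi',\rho)$ is at least $-C\epsilon_k$ whenever $|\xi'-\xi|\le\rho$. Hence
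$$\epsilon_k\le-\sup_{B(\xi,\rho)}\sigma_k\le C(\epsilon_1+\dots+\epsilon_k),$$
and \eqref{3c} gives $\epsilon_k\asymp\eta_k$.

Now put $\epsilon(\theta)=-\sup_{G(\gamma(\theta),\rho)}v$. We have shown that $\log\epsilon(\theta)$ stays in a fixed union of at most $d$ intervals of length $C$. We have also shown that it changes by at most $C$ between nearby values of $\theta$. Therefore its oscillation is at most $2dC$, however long $\gamma$ is. Since $\epsilon(0)\le-v(x')$, the lemma follows.
\end{proof}

\subsection{Descent}
\begin{Lem}\label{H2}
Let $\iota:V'\to V$ be a finite morphism of normal varieties. There is $a\in(0,1)$ such that the following holds for small $r$. Let $U\subset V'$ be open, of small diameter, and let $v\le0$ be psh on the $r^a$-neighbourhood of $\iota(U)$. Then there is a psh function $\tilde v\le0$ on $U$ such that:
\begin{itemize}
\item[(a)] $\sup_{B(w,r)}\tilde v\ge Cv(x)$ if $B(w,r)\subset U$ and $x\in B(\iota w,r)$;
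\item[(b)] $\sup_{B(y,r^\kappa)}v\ge C_\kappa\tilde v(w)$ if $w\in U$, $y\in B(\iota w,r)$ and $\kappa\ge1$.
\end{itemize}
\end{Lem}
\begin{proof}
We may assume the varieties affine, and we keep the notation of the last proof. For $w$ in a Zariski open subset of $V'$, the fibre $F^{-1}(F\iota w)$ has constant cardinality and moves continuously. So there is a nonzero regular function $h$ on $V'$, with $|h|\le1$ on our compact set, such that the points of this fibre other than $\iota w$ are at distance at least $|h(w)|$ from $\iota w$.

For $h(w)\ne0$ put $s(w)=|rh(w)|^k$. Here the integer $k$ is so large that $G(\iota w,3s(w))$ has diameter less than $r|h(w)|$. This set contains only one point of the fibre. Hence the part of it lying over any smaller ball that contains $F\iota w$ is connected. Define
$$\tilde v(w)=\sup_{G(\iota w,s(w))}v .$$
Form $\sigma_1$ on $G(\iota w,3s(w))$. For $w'$ near $w$ we then have
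$$\tilde v(w')=\sup_{|\xi|\le1}\sigma_1\big(F\iota w'+(rh(w'))^k\xi\big).$$
So $\tilde v$ is psh on $\{h\ne0\}$. Being negative, it extends to $U$.

We have $\tilde v(w)\le\sup_{B(\iota w,2r)}v$ for all $w\in U$, so (b) follows from Lemma \ref{H1}. For (a), choose $w'\in B(w,r)$ with $|h(w')|\ge r^{\kappa_1}$. By the local connectedness in Step 1 above, $G(\iota w',s(w'))$ contains $B(\iota w',r^{\kappa_2})$ for a fixed $\kappa_2$. Lemma \ref{H1} gives $\tilde v(w')\ge Cv(x)$.
\end{proof}

\subsection{Several scales}
Let $(X,\Delta)$ be an lc pair, with the notation of \S\ref{seclc}. Choose $a$ valid in the two lemmas for all the varieties $V_S$ and all the maps $\iota$, and halve it. Fix a large constant $K$, a number $L\ge K$, and a point $x_0$ lying on no lc centre.

We construct strata $\tilde X=S_0\supset S_1\supset\dots\supset S_p$ with $\operatorname{codim}S_i=i$, and points $x_i\in V_i:=V_{S_i}$. Suppose that $S_{i-1}$ and $x_{i-1}$ are known. Let $\delta_i$ be the distance from $x_{i-1}$ to the images in $V_{i-1}$ of the strata of codimension one in $S_{i-1}$, with $\delta_i=1$ if there are none. Put $L_i=\min_{m\le i}(-\log\delta_m)$. If $L_i\ge L$, choose $S_i$ and $x_i$ with $d(x_{i-1},\iota x_i)=\delta_i$. Otherwise stop, put $p=i-1$, and redefine $L_j=L$ for all $j>p$. Thus $\infty>L_1\ge L_2\ge\dots\ge L$.

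\begin{Lem}\label{chain}
\
\begin{itemize}
\item[(a)] Let $W$ be an lc centre, and let $i\le p+1$ be the largest index with $\pi(S_{i-1})\not\subset W$. Then $\ell_W(x_0)\lesssim L_i$.
\item[(b)] $\ell_{Z_j'}(x_0)\lesssim L_j$ for all $j$.
\end{itemize}
\end{Lem}
\begin{proof}
(a) Write $\ell_W(x_m)$ for the value of $\ell_W$ at the image of $x_m$ in $X$. For $m\le i$, Theorem \ref{kollar}(a) and (L1) give $\ell_W(x_{m-1})\lesssim1-\log\delta_m$. For $m<i$ we deduce
$$\ell_W(x_m)\gtrsim\min\{\ell_W(x_{m-1}),1-\log\delta_m\}\gtrsim\ell_W(x_{m-1}).$$
Hence $\ell_W(x_0)\lesssim1-\log\delta_m$ for every $m\le i$.

(b) Apply (a) to the component $W$ of $Z_j'$ nearest to $x_0$. If $i\ge j$ or $i=p+1$, we are done. Otherwise $\pi(S_i)\subset Z_j'$ and $i<j$. By \eqref{link}, $\delta_{i+1}=\dots=\delta_j=0$, so $L_j=L_i$.
\end{proof}

Put $r_i=e^{-L_i}$ and $\rho_i=2^ir_i$. Let $V_{p+1}=U_{p+1}=\{x_p\}$, and let $U_{i-1}\subset V_{i-1}$ be the $\rho_i^a$-neighbourhood of $\iota(U_i)$. A point $x\in U_0$ is within $C\rho_i^a$ of $\pi(S_i)$ for $i\le p$. By Lemma \ref{chain}(a),
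\begin{equation}\label{tube}
d(x,x_0)\le e^{-aL/2},\qquad \ell_Z(x)\gtrsim\ell_Z(x_0)\quad(Z\in\cZ,\ x\in U_0).
\end{equation}

Let $v=v_0\le0$ be psh on $U_0$. Applying Lemma \ref{H2} with $r=\rho_i$, we obtain psh functions $v_i\le0$ on $U_i$ for $1\le i\le p$. By part (a) of that lemma and induction, there are points $x_i'\in B(x_i,\rho_i)$ with $v_i(x_i')\ge Cv(x_0)$. Put $v_{p+1}=v_p(x_p')$, with $x_0'=x_0$. Lemma \ref{H2}(b), or Lemma \ref{H1} when $i=p+1$, gives
\begin{equation}\label{step}
\sup_{B(y,\rho_i^\kappa)}v_{i-1}\ge C_\kappa v_i(w)\qquad\big(1\le i\le p+1,\ w\in U_i,\ y\in B(\iota w,\rho_i)\big).
\end{equation}
All of this applies to $\omega$-psh functions after adding a bounded local potential of $\omega$. We draw two conclusions.

\begin{Prop}\label{ext}
Let $\cK\subset O\Subset X$ with $\cK$ compact and $O$ open, and let $\omega$ be a K\"ahler form. Let $\Sigma\subsetneq X$ be a closed algebraic set containing no lc centre. To each $Z\in\cZ$ attach a closed algebraic set $Z^*$, and for $L\ge1$ put
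$$H=-\sum_{Z\in\cZ}\log\big(\ell_Z+\min\{L,\ell_{Z^*}\}\big).$$
There is $C_0$, independent of $L$, with the following property. Let $0\le s\le T$, and let $v$ be $\omega$-psh and bounded above on $O$. If $v\le sH+M$ on $(O\setminus\cK)\cup\{\ell_\Sigma\le C_0L\}$, then $v\le sH+M+C_0$ on $O$.
\end{Prop}
\begin{proof}
Define $H_k\ge H$ by truncating the argument of each logarithm at $k$. Choose $x_0$ off the lc centres at which $v-sH_k$ is within $1$ of its supremum. We must show that $v(x_0)\le sH_k(x_0)+M+C$, and we may assume $x_0\in\cK$.

Perform the construction above with $KL$ in place of $L$. For large $K$, \eqref{tube} gives $U_0\subset O$ and $H_k\le H_k(x_0)+C$ on $U_0$. So $v\le v(x_0)+C$ on $U_0$, and we can apply the construction to $v-v(x_0)-C$.

No $V_i$ with $i\le p$ maps into $\Sigma$. Starting from $y_{p+1}=x_p$, use (L2) and \eqref{step} to choose $y_{i-1}\in B(\iota y_i,\rho_i)$ with $v_{i-1}(y_{i-1})\ge-C$ and $\ell_\Sigma(y_{i-1})\lesssim L_i$. For $i\le p$ we have
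$$\ell_\Sigma(y_i)\gtrsim\min\{\ell_\Sigma(y_{i-1}),L_i\}\gtrsim\ell_\Sigma(y_{i-1}).$$
Hence $\ell_\Sigma(y_0)\lesssim\ell_\Sigma(y_p)\lesssim KL$, which fixes a lower bound for $C_0$. The hypothesis now gives
$$v(x_0)-C\le v(y_0)\le sH(y_0)+M\le sH_k(x_0)+M+C.$$
Let $k\to\infty$.
\end{proof}

For the second conclusion take $(X,\Delta)=(Y_0,E_0)$, and put
$$\cD_c(x_0)=\{x:\ \ell_Z(x)>c\,\ell_Z(x_0)\text{ for all }Z\in\cZ\}.$$

\begin{Prop}\label{meas}
There are $c,C>0$ such that the following holds for all $x_0\notin E_0$ close to $E_0$. If $v\le0$ is $\omega$-psh on $\cD_c(x_0)$, there is a Borel set $G\subset\cD_c(x_0)$ with
$$\mu_0(G)\ge C^{-1}\prod_j\ell_{Z_j'}(x_0),\qquad v\ge C(v(x_0)-1)\ \text{ on }G .$$
\end{Prop}
\begin{proof}
Take $L=K$. For each stratum $S\ne\tilde X$, fix finitely many general points whose images are $e^{-K}$-dense in $V_S$. Let $q$ be such a point of $S_p$ with $d(f_{S_p}(q),x_p)<r_{p+1}$. Near $q$ take coordinates in the unit polydisc with $S_i=\{z_1=\dots=z_i=0\}$ and $\mu_0\asymp\prod_{i\le p}|z_i|^{-2}dV(z)$. Shrinking and rescaling the chart, we may assume that $\pi$ and the $f_{S_i}$ are $1$-Lipschitz. Only finitely many charts occur.

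By (L3) and \eqref{step}, there is $s_p\in S_p$ within $r_{p+1}^2$ of $q$ such that $v_p(f_{S_p}s_p)\ge C(v(x_0)-1)$. Suppose that $s_i\in S_i$ has been found. Replace its $i$-th coordinate by $r_i$, and consider the ball of radius $r_i^2$ about the resulting point of $S_{i-1}$. Its image lies in $B(\iota f_{S_i}s_i,\rho_i)$ and contains a ball of radius $\rho_i^\kappa$. So \eqref{step} gives a point $s_{i-1}$ in it that satisfies the same inequality with a new constant.

We end with $s_0$ such that $v(\pi s_0)\ge C(v(x_0)-1)$. Since $r_1\le r_2\le\cdots$, we have $r_i/2\le|z_i(s_0)|\le2r_i$ for $i\le p$, and the other coordinates are small. Consider the polydisc in the variables $\zeta_i$ given by
$$z_i=z_i(s_0)e^{\zeta_i},\ |\zeta_i|<L_i/4\ \ (i\le p),\qquad z_i=z_i(s_0)+\zeta_i,\ |\zeta_i|<1/2\ \ (i>p).$$
On it $|z_i|\le r_i^{1/2}$ for $i\le p$. By Lemma \ref{chain}(a) it maps into $\cD_c(x_0)$ for small $c$, and so does $U_0$ by \eqref{tube}. By the sub-mean value inequality, $v\ge C(v(x_0)-1)$ on at least half of the polydisc. The polydisc has volume $\asymp\prod_{i\le p}L_i^2$, and it covers its image at most $C\prod_{i\le p}L_i$ times. So the image $G$ of this half has $\mu_0(G)\gtrsim\prod_{i\le p}L_i$. Conclude by Lemma \ref{chain}(b).
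\end{proof}

\section{A priori estimates}
\subsection{Upper bound on the first model}
In this subsection we work on $Y_0$, over $\B$, and drop the index $0$ from $\phi^0_s$, $\Psi^0$, $E_0$ and $\mu_0$.

\begin{Lem}\label{mass}
Given $c\in(0,1)$, there are $c'\in(0,c)$ and $C$ such that the following holds for $x_0\notin E$ close to $E$. If $\psi\le0$ is $\omega$-psh on $\cD_{c'}(x_0)$ and $M\ge1$, then
$$\int_{\cD_c(x_0)\cap\{\psi>-M\}}(\omega+dd^c\psi)^n\le CM^n\prod_j\ell_{Z_j}(x_0)^{-1}.$$
\end{Lem}
\begin{proof}
The function $g=\max_Z\rho_Z/\ell_Z(x_0)$ is negative and $C\omega$-psh. For suitable $c_1,c'$ we have $\cD_c\subset\{g<-2c_1\}$ and $\{g<-c_1/2\}\subset\cD_{c'}$. Put $\tilde g=M(g+c_1)/c_1$. Define $\tilde\psi=\max\{\psi,\tilde g,-M\}$ on $\{g<-c_1/2\}$, and $\tilde\psi=\tilde g$ elsewhere. Then $\tilde\psi$ is $CM\omega$-psh, $|\tilde\psi|\le M$, and $\tilde\psi=\psi$ on $\cD_c\cap\{\psi>-M\}$. So it suffices to bound the mass of $(CM\omega+dd^c\tilde\psi)^n$ on $\cD_c$.

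Fix a point of $E$. Since $\operatorname{codim}Z_j\ge j$, we can choose successively regular functions $f_1,\dots,f_n$ near it, with $f_j=0$ on $Z_j$, having the point as an isolated common zero. After scaling, $F=(f_j)$ maps a neighbourhood properly onto the unit polydisc. The part of $\cD_c$ over the polydisc of radius $1/2$ is mapped into
$$P=\{|w_j|\le e^{-c_2\ell_{Z_j}(x_0)}\text{ for all }j\}.$$
Add to $\tilde\psi$ a local potential of $CM\omega$, and sum over the sheets of $F$. This gives a psh function $h$ on the polydisc with $|h|\le CM$ and $(dd^ch)^n\ge F_*(CM\omega+dd^c\tilde\psi)^n$. The Bedford-Taylor capacity of $P$ is a constant times $\prod\ell_{Z_j}(x_0)^{-1}$. Finitely many such neighbourhoods cover $\cD_c$.
\end{proof}

\begin{Prop}\label{first}
$\phi_s\le s\Psi+C$ for all $s\in[0,T']$.
\end{Prop}
\begin{proof}
Let $\Psi_k=-\sum\log\min\{\ell_Z,k\}$, and let $M$ be the supremum of $\phi_s-s\Psi_k$ in space and time. It is finite by Lemma \ref{qpsh}, and we must bound it independently of $k$. Choose $(x_0,t)$, with $x_0\notin E$, at which it is attained up to $1$. If $M$ is large, then $x_0$ is close to $E$, and $t>0$ because $\phi_0$ is bounded.

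Write $m=\Psi_k(x_0)$. On $\cD_{c'}(x_0)$ we have $\phi_s\le sm+M+C$ for all $s$. Proposition \ref{meas} gives a set $G\subset\cD_c(x_0)$ on which $\phi_t\ge tm+M-C$.

Let $\bar\phi=\frac1t\int_0^t\phi_s\,ds=\bar u_t-\Lambda^0_{t/2}$. Then $\bar\phi\le\frac t2m+M+C$ on $\cD_{c'}(x_0)$. By Lemma \ref{basic}(c), $\bar\phi\ge\frac t2m-C$ on $G$. By Lemma \ref{basic}(e),
$$(C\omega+dd^c\bar\phi)^n\ge c\,e^{(\phi_t-\phi_0)/t}\mu .$$
Integrate this over $G$ and apply Lemma \ref{mass}:
$$e^{m+(M-C)/t}\prod_j\ell_{Z_j'}(x_0)\le C(M+C)^n\prod_j\ell_{Z_j}(x_0)^{-1}.$$
Since $m\ge\Psi(x_0)$, we get $e^{(M-C)/t}\le C(M+C)^n$. As $t\le T$, this bounds $M$.
\end{proof}

\subsection{Subsolutions}
\begin{Prop}\label{sub}
Let $Y=Y_i$, let $\omega$ be a K\"ahler form on $Y$, and let $\Sigma$ be a closed algebraic subset of the fibre over $0$ containing no lc centre. There are $\epsilon,c>0$ and an $\omega$-psh function $\psi=\Psi^i+O(1)$, defined over a neighbourhood of $\bar\B$, such that off the fibre over $0$,
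$$(\omega+dd^c\psi)^n\ge c\,e^{\Psi^i+\epsilon\ell_\Sigma}\mu_i .$$
\end{Prop}
\begin{proof}
Put $\mu'=e^{\epsilon\ell_\Sigma}\mu_i$, and take a log resolution of $(Y,E_i)$ and of $\Sigma$. For small $\epsilon$, in local algebraic coordinates on a polydisc,
$$\mu'\le C\prod_{l\le p}|z_l|^{-2}\prod_{l>p}|z_l|^{-2\beta}dV(z),\qquad\beta<1,$$
where $\{z_l=0\}$, $l\le p$, are the divisors of log discrepancy zero.

\emph{Step 1: fixed scales.} Fix $b\ge1$. We claim that for every family $\lambda=(\lambda_Z)$ of numbers at least $1$ there is an $\frac\omega2$-psh function $v_\lambda$ with $|v_\lambda|\le1$ and
\begin{equation}\label{vl}
\Big(\frac\omega2+dd^cv_\lambda\Big)^n\ge c\prod_Z\lambda_Z^{-1}\,\mu'\qquad\text{on }\{-\rho_Z\le b\lambda_Z\text{ for all }Z\},
\end{equation}
where $c$ is independent of $\lambda$. We may add finitely many functions and multiply by a small constant. So it suffices to find a uniformly bounded $C\omega$-psh function that works in one small chart, on the sector $|z_1|\le\dots\le|z_p|$.

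Write $\lambda_j,\lambda_j'$ for the numbers attached to $Z_j,Z_j'$. As the $Z_j$ decrease, we may assume $\lambda_1\ge\dots\ge\lambda_n$. The stratum $S_l=\{z_1=\dots=z_l=0\}$ dominates an lc centre $W_l$, of codimension $k_l$ say, and $W_l\subset Z_{k_l}\cap Z_l'$. Put $W_0=Y$ and $k_0=0$. On the part of the sector that concerns us,
$$|z_l|\ge e^{-R_l},\qquad R_l=C\min\{\lambda_l',\lambda_{k_l}\}\qquad(l\le p).$$
Let $\mathbf P$ be the product measure displayed above, restricted by these $p$ inequalities and normalised to have mass one. Then $\mu'\le C\big(\prod\lambda_j'\big)\mathbf P$ on that part of the sector.

Embed $Y$ in a projective space. Take general linear forms $s_0,\dots,s_n$, with $s_0\ne0$ on the closure of the chart, and put $f_j=s_j/s_0$. We show that for Borel sets $G\subset(\PP^1)^{n-j+1}$,
\begin{equation}\label{conc}
\mathbf P\{(f_j,\dots,f_n)\in G\}\le Ce^{C\lambda_j}\operatorname{vol}(G)^\gamma
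\end{equation}
with a fixed $\gamma>0$.

Let $l$ be the largest index with $k_l<j$, and split $z=(z',z'')$ with $z'=(z_1,\dots,z_l)$. Since $n-j+1\le\dim W_l$, the functions $f_j,\dots,f_n$ are algebraically independent on $W_l$. So some maximal minor $J$ of their Jacobian matrix in $z''$ does not vanish identically on $\{z'=0\}$. By Weierstrass preparation, if the chart is small, then $\int|J|^{-\alpha}dV(z'')\le C$ uniformly in $z'$, for some $\alpha>0$.

Fix $z'$, and let $G'$ be the set of $z''$ mapped into $G$. The maps are semialgebraic, so their multiplicities are uniformly bounded, and the area formula gives $\int_{G'}|J|^2dV(z'')\le C\operatorname{vol}(G)$. Hence $\operatorname{vol}(G')\le C\eta^\alpha+C\eta^{-2}\operatorname{vol}(G)$ for all $\eta>0$. For $l<l'\le p$ we have $R_{l'}\le C\lambda_j$. So the conditional density of $\mathbf P$ in $z''$ has $L^q$ norm at most $e^{C\lambda_j}$, for some $q>1$. H\"older's inequality proves \eqref{conc}.

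On $(\PP^1)^n$ consider $\theta=\sum\lambda_j^{-1}\omega_{FS}(w_j)$, and let $F=(f_1,\dots,f_n)$. Let $h$ be $\theta$-psh with $\sup h=0$. Put $h_j=\sup_{w_1,\dots,w_{j-1}}h$, so that $h_1=h$ and $h_{n+1}=0$. For almost all $w_{j+1},\dots,w_n$, the function $\lambda_j(h_j-h_{j+1})$ is $\omega_{FS}$-subharmonic in $w_j$ with supremum $0$. Therefore
$$\operatorname{vol}\{h_j-h_{j+1}<-s\}\le Ce^{-c\lambda_js}.$$
By \eqref{conc} and $\lambda_j\ge1$, this set has $F_*\mathbf P$-measure at most $Ce^{-cs}$. Summing over $j$, we obtain $\int e^{-\alpha'h}\,dF_*\mathbf P\le C$, with $\alpha'$ and $C$ independent of $\lambda$. Also $F_*\mathbf P$ has an $L^q$ density for some $q>1$, by \eqref{conc} with $j=1$.

Theorem \ref{DGG} now gives a uniformly bounded $\theta$-psh function $h$ with $(\theta+dd^ch)^n=c_n\big(\prod\lambda_j^{-1}\big)F_*\mathbf P$. Its pull-back satisfies $(F^*\theta+dd^c(h\circ F))^n\ge c_n\big(\prod\lambda_j^{-1}\big)\mathbf P$. With Fubini-Study norms and $C$ large, the function
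$$\max\Big\{h\circ F+\sum_j\lambda_j^{-1}\log(|s_0|^2+|s_j|^2),\ -C\Big\}$$
is uniformly bounded and $C\omega$-psh on $Y$, and it has the required property in the chart. This proves \eqref{vl}.

\emph{Step 2: gluing the scales.} Let each $\lambda_Z$ run through $K,2K,4K,\dots$. Take $K$ so large that $\sum\rho_Z/\lambda_Z$ is always $\frac\omega2$-psh. Put
$$\psi=\sup_\lambda\Big(v_\lambda+\sum_Z\Big(\frac{\rho_Z}{\lambda_Z}-\log\lambda_Z\Big)\Big).$$
The maximum of $\rho_Z/\lambda_Z-\log\lambda_Z$ is $-\log(K-\rho_Z)+O(1)$, so $\psi=\Psi^i+O(1)$. Since $|v_\lambda|\le1$, near a point off $E_i$ only those $\lambda$ with $\lambda_Z\asymp K-\rho_Z$ compete. The implied constants are absolute, and they determine $b$. By \eqref{vl}, each of these finitely many functions satisfies the required inequality near the point. Hence so does their maximum. Being bounded above, $\psi$ extends across $E_i$.
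\end{proof}

\section{Proof of Theorem \ref{main}}
Put $t_i^*=(t_i+t_{i+1})/2$ for $i<N$, and $t_N^*=t_N+T$. When a critical time $t_i$ is fixed, we write $Y^-=Y_{i-1}$, $Y^+=Y_i$ and $\tau=|t-t_i|$, and we use the signs $\pm$ for the objects attached to these models. Put
$$\Psi^\pm_\tau=-\sum_Z\log\big(\ell_Z+\min\{1/\tau,\ell_{\bar Z}\}\big),\qquad\bar\Psi=-\sum_Z\log\ell_{\bar Z}.$$
By Lemma \ref{models}(c),
\begin{equation}\label{order}
\begin{gathered}
\bar\Psi-C\le\Psi_\tau^\pm\le\Psi^\pm,\qquad\Psi_0^\pm=\bar\Psi+O(1),\\
\Psi^\pm_\tau=\Psi^\pm+O\big(\log(2+1/\tau)\big).
\end{gathered}
\end{equation}
We must show that $\phi_t^0=t\Psi^0+O(1)$ on $[0,t_0^*]$, that $\phi^-_t=t\Psi^-_\tau+O(1)$ on $[t_{i-1}^*,t_i]$, and that $\phi^+_t=t\Psi^+_\tau+O(1)$ on $[t_i,t_i^*]$, always for $t\le T'$.

We first choose positive metrics. At each of the times $s=t_i$ and $s=t_i^*$, the divisor $sA-D$ is ample on the corresponding model, which for $s=0$ is $\bar Y_0$. So there is a function $\hat\Lambda_s=\Lambda_s+O(1)$ for which $dd^c\hat\Lambda_s$, on $\B\setminus\{0\}$, is the restriction of a K\"ahler form on that model. Interpolate linearly between these times. Then $\hat\Lambda_t=\Lambda_t+O(1)$ is bounded above, and $\partial_t\hat\Lambda_t=-\log|\sigma_{A^\pm}|^2+O(1)$. Between $t_i$ and an adjacent time $t^*$,
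\begin{equation}\label{pos}
dd^c\hat\Lambda_t\ge2(\bar\omega+\tau\omega)
\end{equation}
for suitable K\"ahler forms $\bar\omega$ on $\bar Y_i$ and $\omega$ on $Y^\pm$. This holds also for $i=0$, with $\tau=t$.

\subsection{Upper bound}
We prove by induction on $i$ that
\begin{equation}\label{ind}
\phi_t^i\le t\Psi^i+C\qquad\text{for }t_i^*\le t\le T'.
\end{equation}
For $i=0$ this holds on all of $[0,T']$, by Proposition \ref{first}. Assume it for $i-1$. We stress that it is assumed also for times beyond $t_i$.

\emph{The cone.} Let $g:Y^-\to\bar Y_i$ be the contraction. Choose $m$ such that $\mathcal L=\mathcal O(-mA^-)$ is a $g$-very ample line bundle. Let $p:Y^\sharp\to Y^-$ be the total space of $\mathcal L^{-1}$, with fibre coordinate $\zeta$, and let
$$\beta:Y^\sharp\longrightarrow X=\operatorname{Spec}_{\bar Y_i}\bigoplus_{k\ge0}g_*\mathcal L^k .$$
The variety $X$ is normal. The map $\beta$ is proper, restricts to $g$ on the zero section, and is an isomorphism elsewhere.

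Put $\Delta^\sharp=p^*E^-+(1-\frac1m)\{\zeta=0\}$. Then $K_{Y^\sharp}+\Delta^\sharp\sim_\Q p^*(A^-+\frac1m\mathcal L)\sim_\Q0$. So $(X,\beta_*\Delta^\sharp)$ is lc and $\beta$ is crepant. Its lc centres are the cones over those of $Y^-$, and none lies in the zero section. Hence its family $\cZ$ consists of the sets $\hat Z=\beta(p^{-1}Z)$ and two empty sets. We have
$$\beta^{-1}(\hat Z)=p^{-1}(Z)\cup\big(\{\zeta=0\}\cap(gp)^{-1}\bar Z\big).$$
So (L1) gives, for $|\zeta|<1$,
\begin{equation}\label{cone}
\ell_{\hat Z}\asymp\ell_Z+\min\{1-\log|\zeta|,\ \ell_{\bar Z}\}.
\end{equation}

Choose the metric on $A^-$ with curvature $\chi\le C\bar\omega$, which is possible because $-A^-$ is $g$-ample. Changing $\phi^-_t$ by a bounded smooth function, we may assume that $\Lambda^-_t=\hat\Lambda_{t_i}-(t-t_i)\log|\sigma_{A^-}|^2$. Then $dd^c\phi_t^-\ge-C\bar\omega-(t-t_i)\chi$, while $dd^c\log|\zeta|^2\ge-m\chi$. Hence
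$$v=\phi^-_t+\frac{\max\{t_i-t,0\}}m\log|\zeta|^2$$
satisfies $dd^cv\ge-C\bar\omega$, and descends to $X$. It is bounded above on $O=\{|\zeta|<1,\ z\in\B\}$.

By \eqref{ind} and \eqref{cone}, we have $v\le-t\sum\log\ell_{\hat Z}+C_\delta$ wherever $|\zeta|\ge\delta$ or $|z|\ge\delta$. Apply Proposition \ref{ext} with $L=1$, with $Z^*=\emptyset$, and with $\Sigma$ the zero section. It shows that the same bound holds on all of $O$, with a fixed constant. For $t<t_i$ evaluate it at $|\zeta|=e^{-1/\tau}$, and for $t\ge t_i$ let $\zeta\to0$. We obtain
\begin{equation}\label{before}
\phi_t^-\le t\Psi_\tau^-+C\quad(t_{i-1}^*\le t\le t_i),\qquad\phi_t^-\le t\bar\Psi+C\quad(t\ge t_i).
\end{equation}

\emph{After the critical time.} Let $t>t_i$. By \eqref{before}, \eqref{order} and Lemma \ref{models}(b),
$$\phi_t^+\le t\Psi^+_\tau+C(1+\tau\ell_{\Sigma_i}).$$
Apply Proposition \ref{ext} on $Y^+$ to $v=\phi_t^+$, with $\Sigma=\Sigma_i$, with $L=1+1/\tau$, and with $Z^*$ the preimage of $\bar Z$. This is allowed by Lemmas \ref{qpsh} and \ref{models}(a). It gives
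$$\phi^+_t\le t\Psi^+_\tau+C\qquad(t_i\le t\le T').$$
This is the required upper bound, and it implies \eqref{ind} for $i$.

\subsection{Lower bound}
We advance through the intervals in order. Let $\psi$ be given by Proposition \ref{sub} for the model in use and the form $\omega$ of \eqref{pos}. On $Y^+$ with $i\ge1$ we take $\Sigma=\Sigma_i$, and otherwise $\Sigma=\emptyset$.

\emph{The first interval.} For $0<t\le t_0^*$ put $w=\hat\Lambda_t+t\psi$. By \eqref{pos}, $(dd^cw)^n\ge e^gdV$ with
$$g=n\log t+\Psi^0-\log|\sigma_{A_0}|^2-C.$$
Since $u_0=\Lambda^0_0+O(1)$, we have $w\le u_0+tg+C$. Lemma \ref{comp}(a) gives $\phi^0_t\ge t\Psi^0-C$.

For the other intervals we use
$$P_\tau=\sum_Z\max\Big\{-\log\Big(\frac K\tau-\rho_Z\Big),\ -\log(K-\rho_{\bar Z})\Big\}.$$
This function increases with $\tau$. Since $\ell_Z\lesssim\ell_{\bar Z}$, it equals $\Psi^\pm_\tau+O(1)$. Moreover $dd^cP_\tau\ge-\frac CK(\bar\omega+\tau\omega)$. We fix $K$ so large that $T\,dd^cP_\tau\ge-(\bar\omega+\tau\omega)$.

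\emph{Before a critical time.} Suppose that the lower bound is known at time $t_{i-1}^*$. For $t_{i-1}^*\le t<t_i$ put
$$w_t=\hat\Lambda_t+(t-\tau)P_\tau+\tau\psi+n\int_{t^*_{i-1}}^t\log(t_i-s)\,ds .$$
Here $0\le t-\tau\le T$. By \eqref{pos}, $dd^cw_t\ge\tau(\omega+dd^c\psi)$. So $(dd^cw_t)^n\ge e^{g_t}dV$ with
$$g_t=n\log\tau+\Psi^--\log|\sigma_{A^-}|^2-C.$$
Now $P_\tau$ decreases with $t$, and $P_\tau\le\Psi^-+C$. Hence
$$\partial_tw\le\partial_t\hat\Lambda_t+2P_\tau-\psi+n\log\tau\le g_t+C.$$
At the initial time, $w=\Lambda_t+t\Psi^-+O(1)\le u_t+C$. Lemma \ref{comp}(b) gives $u\ge w-C$. Since $\psi\ge P_\tau-C$, we conclude that $\phi^-_t\ge t\Psi_\tau^--C$. Letting $t\to t_i$ gives
\begin{equation}\label{wall}
u_{t_i}\ge\Lambda_{t_i}+t_i\bar\Psi-C.
\end{equation}

\emph{After a critical time.} For $t=t_i+\tau\le t_i^*$ put $w=\hat\Lambda_t+t_iP_\tau+\tau\psi$. Then $(dd^cw)^n\ge e^gdV$ with
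$$g=n\log\tau+\Psi^++\epsilon\ell_{\Sigma_i}-\log|\sigma_{A^+}|^2-C .$$
By Lemma \ref{models}(c),
$$\frac{\ell_{\bar Z}}{\ell_Z+\min\{1/\tau,\ell_{\bar Z}\}}\le C(1+\tau\ell_{\Sigma_i}).$$
Therefore
$$t_i(P_\tau-\bar\Psi)\le C\log(1+\tau\ell_{\Sigma_i})+C\le\epsilon\tau\ell_{\Sigma_i}+C'.$$
Together with \eqref{wall}, this gives $w\le u_{t_i}+\tau g+C$. By Lemma \ref{comp}(a), $u_t\ge w-C$, and so $\phi_t^+\ge t\Psi^+_\tau-C$. This completes the proof of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{curv}}
\subsection{The volume form}
Enlarge $T'$ slightly, and let $h$ be a small fixed multiple of $\tau$. By Lemma \ref{basic}(d),
$$\frac{u_{t+h}-u_t}h-Ch\le\dot u_t\le\frac{u_t-u_{t-h}}h+Ch .$$
On $[t-h,t+h]$ the model does not change, and the sum of logarithms in Theorem \ref{main} varies by $O(1)$. Theorem \ref{main} and \eqref{order} therefore give
\begin{equation}\label{udot}
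\dot u_t=-\log|\sigma_A|^2-\sum_Z\log\ell_Z+O(1/\tau).
\end{equation}
This proves (a).

\subsection{The scalar curvature}
Let $f=0$. Then $R=-\ddot u$, and $R\ge-C$ by Lemma \ref{basic}(d). So $\int_{I(\tau,K)}|R|\,dt$ is at most $CK\tau$ plus the difference between the values of $\dot u$ at the two ends of the interval. By \eqref{udot} this difference is $O(1/\tau)$, which proves the upper bound.

For the lower bound, choose a point $x_*$ of the model that lies over $\bar Z$ but not on $Z$. Let $k\ge1$ be the number of members of $\cZ$ for which this is true at $x_*$. Given $\tau$, choose $z\in\B\setminus\{0\}$ so close to $x_*$ that each of the numbers $\ell_Z(z)$, $\ell_{\bar Z}(z)$ is either at least $1/\tau$ or bounded in terms of $x_*$ alone. Put $U(s)=u(z,t_i\pm s)$. If $K^2\tau$ is small, Theorem \ref{main} gives
$$U(s)=(\text{an affine function of }s)+kt_i\log s+O(1)\qquad(\tau\le s\le K^2\tau),$$
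with an error independent of $\tau$ and $K$. By the mean value theorem there are $s_1\in[\tau,K\tau]$ and $s_2\in[K\tau,K^2\tau]$ with
$$U'(s_1)-U'(s_2)\ge\frac{kt_i\log K-C}{(K-1)\tau}-\frac{kt_i\log K+C}{K(K-1)\tau}.$$
For a fixed large $K$ the right side is at least $c/\tau$. Since $U''=-R$ and $R\ge-C$, we obtain $\int_{I(\tau,K^2)}R(z,t)\,dt\ge c/(2\tau)$ for small $\tau$.

To the right of $t_N$ we have $Z_1=\emptyset$ and $\bar Z_1=\{0\}$, so the hypothesis holds there. \qed

\end{document}
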